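# The section conjecture for function fields of dimension at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a function field of transcendence degree at least two over an arbitrary field, and let $F/K$ be any extension. We prove that every section of $G_F\to G_K$ comes from a unique valuation of $F/K$ whose residue field is purely inseparable over $K$. This settles the section conjecture for absolute Galois groups of function fields over algebraically closed fields, in every characteristic. Over uncountable ground fields, such as $\mathbb C$, we also prove the "minimalistic" form conjectured by Bogomolov, Rovinsky and Tschinkel. The method also applies to function fields of curves over sub-$p$-adic fields. Hence the birational section conjecture holds over every infinite finitely generated field that is not a global field.

## 1. Introduction

Let $X\to Y$ be a proper fibration of varieties over an algebraically closed field $k$, with $\dim Y\ge 2$. The section conjecture for function fields predicts that a section of $G_{k(X)}\to G_{k(Y)}$ gives a rational section of $X\to Y$, up to a purely inseparable base change. Bogomolov, Rovinsky and Tschinkel [BRT] single out this criterion as the main open problem of the anabelian program for such fields. They also conjecture a stronger form that uses only abelian-by-central pro-$\ell$ quotients [BRT, Conjecture 1].

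Write $K^i$ for the perfect closure of $K$, and $G_K=\operatorname{Aut}(\bar K/K)$. Sections are continuous homomorphisms. Call a valuation of an extension $F/K$ **rational** if it is trivial on $K$ and its residue field is purely inseparable over $K$. A field is **sub-$p$-adic** if it embeds in a finitely generated extension of $\mathbb Q_p$.

**Theorem A.** *Let $K/k$ be a finitely generated field extension. Assume that either*

1. *$\operatorname{trdeg}(K/k)\ge 2$, with $k$ arbitrary, or*
2. *$\operatorname{trdeg}(K/k)=1$ and $k$ is sub-$p$-adic.*

*Let $F/K$ be any field extension and $s$ a section of $G_F\to G_K$. Then there is a unique rational valuation $u$ of $F/K$ such that $s(G_K)$ lies in the decomposition group of an extension of $u$ to $\bar F$.*

Fix a prime $\ell\ne\operatorname{char}K$. Let $\mathcal G_K$ be the maximal pro-$\ell$ quotient of $G_K$ and $\mathcal G^a_K$ its abelianization. Two elements of $\mathcal G_K^a$ are **commuting-liftable** if their lifts commute in $\mathcal G_K/[\mathcal G_K,[\mathcal G_K,\mathcal G_K]]$.

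**Theorem B.** *Let $k$ be algebraically closed, $K/k$ finitely generated of transcendence degree at least $2$, and $F/K$ any extension. Let $\xi$ be a section of $\mathcal G^a_F\to\mathcal G^a_K$ that preserves commuting-liftable pairs. Assume that either*

- *(a) $k$ is uncountable, or*
- *(b) $\xi$ is induced by a section of $\mathcal G_F\to\mathcal G_K$.*

*Then the image of $\xi$ lies in the decomposition group of a unique rational valuation of $F/K$.*

Taking the centre of this valuation on a proper model, case (a) proves [BRT, Conjecture 1] over every uncountable algebraically closed field.

**Corollary C.** *Let $K$ be as in Theorem A, for example an infinite finitely generated field that is not a global field. Let $X/K$ be smooth, proper and geometrically connected.*

1. *If $X$ is a curve, every section of $G_{K(X)}\to G_K$ arises from a unique point of $X(K^i)$.*
2. *If $\operatorname{char}K=0$, then $X(K)\neq\emptyset$ if and only if $G_{K(X)}\to G_K$ splits.*

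Some hypothesis is needed in transcendence degree one. The group $G_{\mathbb C(t)}$ is projective, so sections exist over $\mathbb C(t)$ even for curves without rational points. We prove nothing over global fields, and the minimalistic conjecture remains open for countable $k$ when (b) is not assumed.

### Previous results

- Bogomolov, Rovinsky and Tschinkel [BRT] treat the geometric problem under a rationality assumption: the Kummer dual of $\xi$ must send functions to functions, rather than to elements of the $\ell$-adic completion. Proving such rationality is the main step here.
- The birational section conjecture over $p$-adic fields is due to Koenigsmann [Ko] for curves and to Stix [St] in higher dimension.
- Saïdi and Tyler [ST] proved it over finitely generated fields of characteristic $0$, *assuming* it over all number fields, where it is still open.
- Bresciani [Br] proved that a section over a finitely generated field $k/\mathbb Q$ is geometric or cuspidal if its base change to $k(t)$ is birationally liftable. Pop [Po] gave minimalistic versions over much more general $k$. Both concern sections over $k(t)$ of a constant curve that lie above a section over $k$.
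- For generic curves see Hain [Ha] and Luo–Watanabe [LW].
- Proofs of the $p$-adic section conjecture and of the Bogomolov–Pop conjecture were recently announced [OA1, OA2]. They concern local base fields and isomorphisms of Galois groups respectively, and are not used here.

To my knowledge, the conclusion of Theorem A was not known for any of the fields $K$ that it covers.

### Method

Bresciani's key idea is to turn a section $s$ into a "polynomial $t-s$" in $\widehat{k(t)^*}$. He locates its divisor by local arguments and uses its specializations to show that it is an actual polynomial.

We apply this idea to the classes $\psi(x-a)\in\widehat K$, where $x\in F$, $a\in k$, and $\psi$ is the Kummer dual of the section. The new step is to take $x$ congruent to a known function $t\in K$ along one divisor. This forces almost every $\psi(x-a)$ to have a zero. These zeros lie in the fibres of a pencil, and specializing to the chosen divisor gives $\psi(x-a)=[g-a]$ for an actual function $g$. The map $x\mapsto g$ then extends to a place.

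As in [Po], the local input is the theory of commuting-liftable pairs of Bogomolov–Tschinkel [BT], in the form given by Topaz [Top]. Producing pencils from Albanese varieties is a known technique; compare [Tot, BPS]. Passing to the fixed field of a section follows [Ko].

## 2. Notation and two quoted theorems

For a field $E$ with $\operatorname{char}E\neq\ell$, put
$$\widehat E=\varprojlim_n E^*/E^{*\ell^n}=H^1(E,\mathbb Z_\ell(1)),$$
and write $[f]$ for the class of $f$. Purely inseparable extensions do not change $\widehat E$, so $[f]\in\widehat E$ makes sense for nonzero $f\in E^i$. A valuation $v$ has ring $\mathcal O_v$, maximal ideal $\mathfrak m_v$ and residue field $\kappa(v)$. Discrete valuations have value group $\mathbb Z$.

Let $\Lambda$ be $\mathbb Z_\ell$ or $\mathbb Z/\ell$, and assume that $E$ contains $\mu_{\ell^\infty}$ or $\mu_{2\ell}$ respectively. After a choice of roots of unity, Kummer theory identifies $\mathcal G^a_E\otimes_{\mathbb Z_\ell}\Lambda$ with $\mathcal A_E=\operatorname{Hom}(E^*,\Lambda)$. Elements $\sigma,\tau\in\mathcal A_E$ form a **C-pair** if
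$$\sigma(z)\tau(1-z)=\sigma(1-z)\tau(z)\qquad\text{for all }z\ne0,1.$$

**Theorem T** (Topaz [Top]).

1. *A pair is a C-pair if and only if it is commuting-liftable. For $\Lambda=\mathbb Z/\ell$ this refers to Topaz's mod-$\ell$ notion, which is also preserved by homomorphisms of pro-$\ell$ groups.*
2. *Let $\nu\in\mathcal A_E$, and let $Z$ be the group of all elements forming a C-pair with $\nu$. Suppose $Z$ contains a pair that is not a C-pair. Then $E$ has a valuation $w$ with $\nu(\mathcal O_w^*)=0$ and $\tau(1+\mathfrak m_w)=0$ for all $\tau\in Z$.*

Part 1 is the main theorem of Part 2 of [Top]. Part 2 is [Top, Theorem 1(2)] with $n=N\in\{1,\infty\}$, applied to $I\le Z$, where $I$ consists of the elements of $Z$ forming a C-pair with all of $Z$. The maximality condition of that theorem holds because $\nu\in I$.

**Theorem M** (Mochizuki [Mo, Theorem A], for the pro-variety $\operatorname{Spec}K$). *Let $k$ be sub-$p$-adic and $K$ the function field of a smooth geometrically connected $k$-variety. Let $V/k$ be a hyperbolic curve with geometrically pro-$p$ fundamental group $\Pi_V$. Every open homomorphism $G_K\to\Pi_V$ over $G_k$ is induced, up to conjugation, by a dominant $k$-morphism $\operatorname{Spec}K\to V$.*

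Theorem M is used only for case 2 of Theorem A.

## 3. Two lemmas on valuations

Let $K\subset F$ contain the roots of unity required for $\Lambda$. A **C-section** is a section $\xi:\mathcal A_K\to\mathcal A_F$ of the restriction map that preserves C-pairs. By Theorem T(1), the map $\xi$ of Theorem B is a C-section, and every section of $G_F\to G_K$ or $\mathcal G_F\to\mathcal G_K$ induces one.

For a discrete valuation $v$ of $K$ with uniformizer $\pi$, put
$$\mathcal D_v=\{\tau\in\mathcal A_K:\tau(1+\mathfrak m_v)=0\}.$$
This group contains $v$. Each discrete valuation $\operatorname{ord}_P$ of $\kappa(v)$ gives an element $\tau_P\in\mathcal D_v$, defined by $\tau_P(f)=\operatorname{ord}_P\big(\overline{f\pi^{-v(f)}}\big)$.

**Lemma 1.** *Let $\xi$ be a C-section, and suppose $\kappa(v)$ has two distinct discrete valuations. Then $F$ has a valuation $w$ such that*
$$\mathcal O_w\cap K=\mathcal O_v,\qquad \xi(v)(\mathcal O_w^*)=0,\qquad \xi(\tau)(1+\mathfrak m_w)=0\ \text{ for all }\tau\in\mathcal D_v .$$

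*Proof.* First, $(v,\tau)$ is a C-pair for every $\tau\in\mathcal D_v$. If $v(z)<0$, then $1-z\in -z(1+\mathfrak m_v)$, so each character takes the same value on $z$ and $1-z$. If $v(z)\ge0$, both sides of the defining identity vanish.

Let $P\ne Q$ be discrete valuations of $\kappa(v)$. By approximation, choose a unit $t$ with $\operatorname{ord}_P\bar t=\operatorname{ord}_Q(1-\bar t)=1$. Evaluating at $z=t$ shows that $(\xi(\tau_P),\xi(\tau_Q))$ is not a C-pair. Theorem T(2), with $\nu=\xi(v)$, now gives a valuation $w$ with the last two properties.

Let $w_0=w|_K$. It is nontrivial because $\xi(v)(\pi)=1$, and the characters $v,\tau_P,\tau_Q$ kill $1+\mathfrak m_{w_0}$. If $w_0$ were independent of $v$, approximation would give an element of $1+\mathfrak m_{w_0}$ of $v$-value $1$. So they are dependent. Since $v$ has rank one, $\mathcal O_{w_0}\subset\mathcal O_v$.

Let $\bar w$ be the valuation induced by $w_0$ on $\kappa(v)$. If it were nontrivial, the same argument would give $\mathcal O_{\bar w}\subset\mathcal O_P\cap\mathcal O_Q$. This is impossible, because the overrings of a valuation ring are totally ordered. Hence $\mathcal O_{w_0}=\mathcal O_v$. ∎

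The next lemma shows that it is enough to understand a single residue class $t+\mathfrak m_w$. It needs no roots of unity.

**Lemma 2.** *Let $\psi:F^*\to\widehat K$ be a homomorphism with $\psi(f)=[f]$ for $f\in K^*$. Let $v$ be a discrete valuation of $K$ and $w$ a valuation of $F$ with $\mathcal O_w\cap K=\mathcal O_v$. Let $\mathfrak n$ be the maximal ideal of the extension of $v$ to $K^i$, and let $t\in K$ satisfy $v(t)=v(1-t)=0$. Assume:*

- *(i) the map $1+\mathfrak n\to\widehat K$ is injective;*
- *(ii) for each $x\in t+\mathfrak m_w$ there is $g\in t+\mathfrak n$ with $\psi(x)=[g]$ and $\psi(1-x)=[1-g]$.*

*Then there is a unique rational valuation $u$ of $F/K$ with $\psi(1+\mathfrak m_u)=1$.*

*Proof. Existence.* Let $a\in1+\mathfrak m_w$. By (ii) for $x=ta$, and by (i), there is a unique $\lambda(a)\in1+\mathfrak n$ with $\psi(a)=[\lambda(a)]$. The map $\lambda$ is a homomorphism and is the identity on $1+\mathfrak m_v$.

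For $a,b\in1+\mathfrak m_w$, put $c=ta+(1-t)b\in 1+\mathfrak m_w$. Apply (ii) to $x=ta/c$, for which $1-x=(1-t)b/c$. This gives $g=t\lambda(a/c)$ and $1-g=(1-t)\lambda(b/c)$. Adding these,
$$\lambda\big(ta+(1-t)b\big)=t\lambda(a)+(1-t)\lambda(b).$$
Define $\mu:\mathfrak m_w\to\mathfrak n$ by $\mu(z)=\lambda(1+z)-1$. Then
$$\mu\big(tz+(1-t)z'\big)=t\mu(z)+(1-t)\mu(z')=\mu(tz)+\mu\big((1-t)z'\big),$$
where the second equality follows from the cases $z'=0$ and $z=0$ of the first. Since $t$ and $1-t$ are units, $\mu$ is additive. Expanding $\lambda((1+z)(1+z'))=\lambda(1+z)\lambda(1+z')$ then gives $\mu(zz')=\mu(z)\mu(z')$. Also, $\mu$ is the identity on $\mathfrak m_v$.

Let $\pi$ be a uniformizer of $v$. The ring $\mathcal O_u=\mathcal O_w[1/\pi]=\bigcup_n\pi^{-n}\mathfrak m_w$ is a valuation ring containing $K$. The formula $\rho(y)=\pi^{-n}\mu(\pi^ny)$, for large $n$, defines a $K$-algebra homomorphism $\rho:\mathcal O_u\to K^i$. Its image lies between $K$ and $K^i$, so it is a field, and $\ker\rho=\mathfrak m_u$. Thus $u$ is rational. For $z\in\mathfrak m_u\subset\mathfrak m_w$ we have $\mu(z)=\rho(z)=0$, so $\psi(1+z)=1$.

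*Uniqueness.* Let $u$ be any rational valuation with $\psi(1+\mathfrak m_u)=1$, and let $\rho:\mathcal O_u\to K^i$ be its residue map. For a unit $y$, choose a power $q$ of the characteristic exponent with $\rho(y)^q\in K$. Then $y^q/\rho(y)^q\in1+\mathfrak m_u$, so $\psi(y)=[\rho(y)]$. We claim that
$$\mathfrak m_u=\{z\in F: 1+fz\in\ker\psi\text{ for all }f\in K\}.$$
The inclusion $\subset$ is clear. If $z$ is a unit, take $f=\pi^{-n}$ with $n$ large. Then $\psi(1+fz)=[1+f\rho(z)]$ has nonzero $v$-value. If $z\notin\mathcal O_u$, then $\psi(1+fz)=[f]\psi(z)$ for $f\ne0$, and this is nontrivial for $f=1$ or $f=\pi$. This proves the claim, which determines $u$. ∎

## 4. Proof of Theorem B

In this section $k$ is algebraically closed and $\Lambda=\mathbb Z_\ell$. Let $\psi:\widehat F\to\widehat K$ be the Kummer dual of $\xi$. We write $\psi(y)$ for $\psi([y])$. Thus $\tau(\psi(y))=\xi(\tau)(y)$, and $\psi(f)=[f]$ for $f\in K^*$. The decomposition group in $\mathcal G_F^a$ of a rational valuation $u$ is the annihilator of $1+\mathfrak m_u$. So it suffices to verify the hypotheses of Lemma 2.

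### 4.1. Set-up

For a function field $E/k$, the group $E^*/k^*$ embeds in a group of divisors and is therefore free. Hence $\widehat E$ is torsion-free, and $[f]=1$ only for $f\in k^*$.

For function fields $E\subset E'$, the map $\widehat E\to\widehat{E'}$ is injective. For a finite extension this follows from the norm. If $E$ is algebraically closed in $E'$, it already holds modulo each $\ell^n$. The general case combines the two. We regard these maps as inclusions.

A *divisorial* valuation is the order of vanishing along a prime divisor of a normal model. Up to scaling, this notion is stable under extension and restriction in finite field extensions.

Let $v$ be divisorial and $\theta\in\widehat K$. If $v(\theta)=0$, reducing unit representatives of $\theta$ defines $\theta|_v\in\widehat{\kappa(v)}$. Say that $\theta$ is **trivial at $v$** if $v(\theta)=0$ and $\theta|_v=1$. This means that $\theta$ is represented modulo each $\ell^n$ by an element of $1+\mathfrak m_v$. Since $\kappa(v)^*/k^*$ is free, it also means that $\mathcal D_v$ kills $\theta$.

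As $\operatorname{trdeg}(K/k)\ge2$, Lemma 1 applies to every divisorial $v$. Fix a resulting valuation $w_v$ for each $v$. It is trivial on $k$, and
$$y\in\mathcal O_{w_v}^*\ \Longrightarrow\ v(\psi(y))=0,\tag{1}$$
$$y\in1+\mathfrak m_{w_v}\ \Longrightarrow\ \psi(y)\text{ is trivial at }v.\tag{2}$$
For a prime divisor $D$ we write $w_D$ for the valuation attached to $\operatorname{ord}_D$.

Now fix one divisorial valuation $v$. Choose distinct $a_1,a_2,a_3\in k$ and distinct divisorial valuations $P_1,P_2,P_3$ of $\kappa(v)$. By approximation, choose $t\in\mathcal O_v$ with
$$\operatorname{ord}_{P_j}(\bar t-a_j)=1\qquad(j=1,2,3).\tag{3}$$
In particular $\bar t\notin k$. Hypothesis (i) of Lemma 2 holds because $k^*\cap(1+\mathfrak n)=\{1\}$.

To prove (ii), fix $x\in t+\mathfrak m_{w_v}$. Applying (2) to $(x-a)/(t-a)$ gives
$$v(\psi(x-a))=0,\qquad\psi(x-a)|_v=[\bar t-a]\qquad\text{for all }a\in k.\tag{4}$$

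### 4.2. The classes $\psi(x-b)$ have zeros

**Lemma 3.** *There is a smooth model $U$ of $K$ such that, for all but finitely many $b\in k$, some prime divisor $D_b\subset U$ satisfies $w_{D_b}(x-b)>0$. The $D_b$ are pairwise distinct, and $\psi(x-a)$ is trivial at $D_b$ whenever $a\ne b$.*

The proof uses only (1), (2), (4) and $\bar t\notin k$.

*Proof.* Choose a smooth model $U$ on which $v$ is the order along a smooth prime divisor $C$, with $\bar t$ regular on $C$. The set $\bar t(C)$ is cofinite in $k$. We show that $D_b$ exists for all but at most one $b\in\bar t(C)$.

Suppose it fails for two values $a\neq b$. Then $r=(x-a)/(x-b)$ is a $w_D$-unit for every prime divisor $D\subset U$. Indeed, if $w_D(x)<0$, the numerator and denominator have the same value, and otherwise both are units.

Let $\phi\in K^*$ represent $\psi(r)$ modulo $\ell^n$. By (1), its divisor on $U$ is divisible by $\ell^n$. Let $P$ be a component of $\bar t^{-1}(a)\subset C$. Since $\mathcal O_{U,P}$ is factorial, we may change $\phi$ by an $\ell^n$-th power so that it is a unit at $P$. By (4),
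$$\operatorname{ord}_P\frac{\bar t-a}{\bar t-b}\equiv\operatorname{ord}_P(\phi|_C)=0\pmod{\ell^n}.$$
The left side is a positive integer independent of $n$, which is a contradiction.

The $D_b$ are distinct because each $w_D$ is trivial on $k$. The last assertion is (2) applied to $(x-a)/(b-a)$. ∎

### 4.3. The zeros lie in a pencil

**Lemma 4.** *Let $I\to B$ be a dominant morphism of integral $k$-varieties with geometrically integral generic fibre. Let $\phi\in k(I)^*$ and $m=\ell^n$. Suppose that, for a Zariski-dense set of $b\in B(k)$, the fibre $I_b$ is integral, $\phi$ is a unit at its generic point, and $\phi|_{I_b}\in k(I_b)^{*m}$. Then $\phi\in k(B)^*\,k(I)^{*m}$.*

*Proof.* Let $J$ be the étale cover $z^m=\phi$ of the open set where $\phi$ is a unit. For a dense set of $b$, the fibre $J_b$ has $m$ irreducible components. By constructibility [EGA, §9.7], so does the geometric generic fibre of $J\to B$. Hence $\phi$ is an $m$-th power in $k(I)\,\overline{k(B)}$. Its Kummer character therefore factors through the surjection $G_{k(I)}\to G_{k(B)}$, and so is the character of an element of $k(B)^*$. ∎

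**Proposition 5.** *There are a finite extension $M/K$, a subfield $k\subset N\subset M$ of transcendence degree one over $k$, and an infinite set $A\subset k$ containing $0$ and $1$, such that*
$$\psi(x-a)\in\widehat N\subset\widehat M\qquad\text{for all }a\in A.$$

*Proof in case (a).* Let $S$ be a projective closure of $U$, and replace the $D_b$ by their closures. There are uncountably many of them, so infinitely many have the same Hilbert polynomial.

In the Hilbert scheme, take a positive-dimensional irreducible component of the closure of these points. Shrinking it gives an integral variety $B$ and a flat family $I\subset S\times B$ of pairwise distinct, geometrically integral divisors. The points of $B$ corresponding to divisors $D_b$ are dense. The total space $I$ is integral and dominates $S$.

Let $A$ be any countably infinite subset of $k$ containing $0$ and $1$. For $a\in A$, let $\phi_{a,n}\in K^*$ represent $\psi(x-a)$ modulo $\ell^n$. By Lemma 3, it restricts to a nonzero $\ell^n$-th power on all but finitely many $D_b$. Lemma 4 gives
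$$\phi_{a,n}=\beta_{a,n}\,h_{a,n}^{\ell^n},\qquad\beta_{a,n}\in k(B)^*,\quad h_{a,n}\in k(I)^*.\tag{5}$$

Since $k$ is uncountable, we can choose $b_0\in B(k)$ such that all $\beta_{a,n}$ are units at $b_0$, and all $\phi_{a,n}$ and $h_{a,n}$ are units at the generic point of $I_{b_0}$, in $S$ and $I$ respectively. Let $T\subset B$ be an integral curve through $b_0$. Then $I_T$ is integral, has the same dimension as $S$, and dominates $S$.

Put $M=k(I_T)$ and $N=k(T)$. The identities (5) restrict to $I_T$ and give $\phi_{a,n}\in N^*M^{*\ell^n}$. As $N$ is algebraically closed in $M$, the resulting classes in $N^*/N^{*\ell^n}$ are unique, hence compatible in $n$. So $\psi(x-a)\in\widehat N$.

*Proof in case (b).* Let $s:\mathcal G_K\to\mathcal G_F$ be a section inducing $\xi$.

**Step 1: a nonzero class coming from a curve of positive genus.** Let $\Pi$ be the pro-$\ell$ fundamental group of $\mathbb A^1_k\setminus\{a_1,a_2,a_3\}$. The $F$-point $x$ gives a homomorphism
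$$\sigma:\mathcal G_K\xrightarrow{s}\mathcal G_F\to\Pi.$$
It pulls back the Kummer basis of $H^1(\Pi,\mu_\ell)$ to the classes $\psi(x-a_j)$. These are independent modulo $\ell$ by (3) and (4). By the Frattini argument, $\sigma$ is surjective.

Let $Y$ be the smooth projective curve with function field $k(x,y)$, where $y^\ell=\prod_j(x-a_j)$. Its genus is at least one. It corresponds to a subgroup $\Pi'\subset\Pi$ of index $\ell$. Define $K'/K$ by $\mathcal G_{K'}=\sigma^{-1}(\Pi')$, and put $F'=FK'(y)$. Then $s$ restricts to a section $\mathcal G_{K'}\to\mathcal G_{F'}$. Its dual $\psi':\widehat{F'}\to\widehat{K'}$ is compatible with $\psi$.

Choose a nonzero $\alpha\in H^1(Y,\mathbb Z_\ell(1))\subset\widehat{k(Y)}$, and let $\theta\in\widehat{K'}$ be its image under $\psi'$. Then $\theta\ne1$, because $\mathcal G_{K'}$ surjects onto $\Pi'$ and hence onto the pro-$\ell$ fundamental group of $Y$.

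**Step 2: local behaviour of $\theta$.** Lemma 1 for $F'/K'$ gives valuations $w_{v'}$ satisfying (1) and (2), for all divisorial valuations $v'$ of $K'$. There are two cases.

- If $w_{v'}$ is trivial on $k(Y)$, then $v'(\theta)=0$ by (1).
- Otherwise $w_{v'}$ is centred at a closed point $Q\in Y$. Since $\alpha$ has zero divisor and $k$ is algebraically closed, $\alpha$ is represented modulo each $\ell^n$ by an element of $1+\mathfrak m_Q$. So $\theta$ is trivial at $v'$ by (2).

Thus $v'(\theta)=0$ for every divisorial $v'$.

Property (4) persists for an extension of $v$ to $K'$, so Lemma 3 applies to $F'/K'$. The divisors $D_b$ that it gives fall under the second case, because $w_{D_b}(x-b)>0$.

By [dJ], there is a smooth projective variety $S$ whose function field $M$ is finite over $K'$. An open subset of $S$ is finite and surjective over a dense open subset of the model in Lemma 3. So all but finitely many $D_b$ lie under prime divisors $E_b\subset S$. We now have:

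- $\theta\in\widehat M$ is nontrivial and has zero divisor on $S$, so it is a nonzero element of $H^1(S,\mathbb Z_\ell(1))$;
- the $E_b$ are infinitely many distinct prime divisors of $S$;
- $\theta$, and $\psi(x-a)$ for every $a\ne b$, are trivial at $E_b$.

**Step 3: the pencil.** Choose smooth projective alterations $\tilde E_b\to E_b$. The pullback of $\theta$ to $\tilde E_b$ vanishes at the generic point, so it vanishes.

Let $A_0\subset\operatorname{Alb}(S)$ be the abelian subvariety generated by the images of all $\operatorname{Alb}(\tilde E_b)$. Finitely many of these already generate it. Under the identification
$$H^1(S,\mathbb Z_\ell(1))=\operatorname{Hom}(T_\ell\operatorname{Alb}(S),\mathbb Z_\ell(1)),$$
the class $\theta$ kills a subgroup of finite index in $T_\ell A_0$, and hence all of $T_\ell A_0$. Therefore $A_0\neq\operatorname{Alb}(S)$.

The morphism $S\to\operatorname{Alb}(S)/A_0$ is thus nonconstant, and it maps each $E_b$ to a point. Its image is a curve. Otherwise the fibre components of dimension at least $\dim S-1$ would lie in a proper closed subset, which cannot contain infinitely many prime divisors.

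Let $S\to T$ be the Stein factorization, and put $N=k(T)$. This field is algebraically closed in $M$. Since $T$ is a curve over a perfect field, the generic fibre is geometrically integral. So almost all fibres are integral, and almost all $E_b$ are fibres. Lemma 4, applied modulo each $\ell^n$, gives $\psi(x-a)\in\widehat N$ for every $a\in k$. ∎

### 4.4. The classes $\psi(x-a)$ are functions

Take $M,N,A$ from Proposition 5, and extend $v$ to a divisorial valuation $v'$ of $M$.

The valuation $v'$ is trivial on $N$. Otherwise $N$ would have residue field $k$, and every element of $\widehat N$ of $v'$-value $0$ would be trivial at $v'$. This contradicts $\psi(x)|_{v'}=[\bar t]\ne1$. Reduction therefore embeds $N$ in $\kappa(v')$. By (4),
$$[\bar t-a]\in\widehat N\subset\widehat{\kappa(v')}\qquad(a\in A).$$

Let $T$ be the smooth projective curve of $N$. Choose a normal projective model $C'$ of $\kappa(v')$ on which both $h:C'\to T$ and $\bar t:C'\to\mathbb P^1$ are morphisms. For $a\in A$,
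$$\operatorname{div}(\bar t-a)=\sum_{Q\in T}c_Q\,h^*Q,\qquad c_Q\in\mathbb Z_\ell .$$
Comparing coefficients shows that each $c_Q$ is rational. So $\bar t^{-1}(a)$ is the nonempty union of those fibres of $h$ for which $c_Q>0$.

Since $A$ is infinite, the image of $(h,\bar t):C'\to T\times\mathbb P^1$ has infinitely many one-point fibres over $T$. It is therefore a curve that is purely inseparable over $T$. In other words, there is $g\in N^i$ whose residue at $v'$ is $\bar t$.

For $a\in A$, the elements $\psi(x-a)$ and $[g-a]$ of $\widehat N$ have the same image in $\widehat{\kappa(v')}$, so they are equal. In particular,
$$\psi(x)=[g],\qquad\psi(1-x)=[1-g].$$

It remains to descend $g$. Let $\gamma$ be a $K$-automorphism of a finite normal extension of $K$ containing $M(g)$. It fixes $\psi(x)$ and $\psi(1-x)$. Hence $\gamma g=cg$ and $1-\gamma g=c'(1-g)$ with $c,c'\in k^*$. As $g\notin k$, this forces $c=c'=1$. So $g\in K^i$, and therefore $g\in t+\mathfrak n$.

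This proves hypothesis (ii) of Lemma 2, and with it Theorem B. ∎

## 5. Function fields of curves over sub-$p$-adic fields

Here a valuation of residue characteristic $p$ replaces the chosen divisor, and Theorem M replaces the pencil.

**Proposition 6.** *Let $k$ be sub-$p$-adic with $\mu_{2p}\subset k$, and let $K$ be the function field of a smooth geometrically connected curve over $k$. Take $\ell=p$. Let $s$ be a section of $G_F\to G_K$, and let $\psi=s^*:\widehat F\to\widehat K$. Then there is a unique rational valuation $u$ of $F/K$ with $\psi(1+\mathfrak m_u)=1$.*

*Proof.* A finitely generated extension of $\mathbb Q_p$ has a discrete valuation of residue characteristic $p$, obtained by extending a Gauss valuation. Restrict such a valuation to $k$, and call its residue field $\kappa_0$. Take the Gauss extension to a subfield $k(z)\subset K$ with $z$ transcendental, and extend it to a discrete valuation $v$ of $K$. Then $\kappa(v)$ is a function field in one variable over $\kappa_0$.

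Take $\Lambda=\mathbb Z/p$, and let $w$ be given by Lemma 1. For a place $P$ of $\kappa(v)/\kappa_0$, the character $\tau_P$ kills the units of $k$. For all but finitely many $P$ it also kills a fixed uniformizer of $k$. So we can choose $P\ne Q$ with $\tau_P(k^*)=\tau_Q(k^*)=0$. Choose a unit $t$ with
$$\operatorname{ord}_P\bar t=\operatorname{ord}_Q(1-\bar t)=1.$$
We verify the hypotheses of Lemma 2.

(i) Suppose $c\in1+\mathfrak m_v$ and $c=c_n^{p^n}$ for every $n$. As the residue characteristic is $p$, we have $c_n\in1+\mathfrak m_v$. Hence $v(c-1)>n$ for all $n$, and $c=1$.

(ii) Let $x\in t+\mathfrak m_w$. By Lemma 1,
$$\tau(\psi(x))=\tau(t),\qquad\tau(\psi(1-x))=\tau(1-t)\qquad(\tau\in\mathcal D_v).\tag{6}$$
So $(\tau_P,\tau_Q)$ takes the values $(1,0)$ and $(0,1)$ on $\psi(x)$ and $\psi(1-x)$. These two classes are therefore independent in $K^*/k^*K^{*p}$. By inflation–restriction, that group embeds in $H^1(K\bar k,\mu_p)$.

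Let $V=\mathbb P^1_k\setminus\{0,1,\infty\}$, with coordinate $X$ and geometric pro-$p$ fundamental group $\Delta_V$. The point $x\in V(F)$ gives a homomorphism over $G_k$,
$$\sigma:G_K\xrightarrow{s}G_F\to\Pi_V .$$
It pulls back the Kummer classes of $X$ and $1-X$ to $\psi(x)$ and $\psi(1-x)$. Modulo $p$, these Kummer classes form a basis of $H^1(\Delta_V,\mu_p)$. By the Frattini argument, $\sigma(G_{K\bar k})=\Delta_V$, so $\sigma$ is surjective.

By Theorem M, $\sigma$ is induced by some $g\in V(K)$. Hence $\psi(x)=[g]$ and $\psi(1-x)=[1-g]$ in $\widehat K$.

It remains to show that $g\in t+\mathfrak m_v$. The values of $(\tau_P,\tau_Q)$ on $g$ and $1-g$ are nonzero and distinct. This excludes $v(g)>0$, $v(1-g)>0$ and $v(g)<0$, so both elements are units. By (6), there are $\alpha,\beta\in\kappa(v)^*$ with
$$\bar g=\bar t\alpha^p,\qquad 1-\bar g=(1-\bar t)\beta^p.$$
Adding these in characteristic $p$ gives $(1-\beta)^p=\bar t\,(\alpha-\beta)^p$. Since $\bar t$ is not a $p$-th power, $\alpha=\beta=1$. Thus $\bar g=\bar t$. ∎

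## 6. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Let $L\subset\bar F$ be the fixed field of $s(G_K)$. It is perfect, restriction $G_L\to G_K$ is an isomorphism, and $\bar F=L\bar K$.

In case 1, put $K_1=K\bar k$ and choose any prime $\ell\ne\operatorname{char}K$. In case 2, put $K_1=K(\mu_{2p})$ and $\ell=p$. The algebraic closure of $k$ in $K_1$ is then again sub-$p$-adic.

Let $L_1=LK_1$. Restriction $G_{L_1}\to G_{K_1}$ is an isomorphism. Its inverse is a section, and it gives a $G_L$-equivariant map
$$\psi_1:L_1^*\to\widehat{L_1}\cong\widehat{K_1}.$$
By Theorem B(b) or Proposition 6, there is a unique rational valuation $u_1$ of $L_1/K_1$ with $\psi_1(1+\mathfrak m_{u_1})=1$.

*Existence.* By uniqueness, $G_L$ stabilizes $\mathcal O_{u_1}$. The residue map $\mathcal O_{u_1}\to K_1^i$ is equivariant, because a purely inseparable extension of $K_1$ has only one $K_1$-embedding into $K_1^i$. It therefore sends $\mathcal O_{u_1}\cap L$ into $\bar K^{G_K}=K^i$. So $u_L=u_1|_L$ is a rational valuation of $L/K$.

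Let $K'/K$ be finite and separable. The residue field of any extension of $u_L$ to $LK'$ contains $K'$. Its residue degree is thus at least $[K':K]=[LK':L]$. By the fundamental inequality, this extension is unique. Hence $u_L$ extends uniquely to $\bar F=L\bar K$, and $s(G_K)=G_L$ stabilizes the extension. The valuation $u=u_L|_F$ has the required property.

*Uniqueness.* Let $\tilde u$ be a valuation of $\bar F$ that is stabilized by $G_L$ and is rational on $F$. Its residue field is $\bar K$, and its residue map is $G_L$-equivariant. So $\tilde u|_{L_1}$ is rational over $K_1$.

It is also henselian, because $G_{L_1}$ permutes its extensions transitively and fixes $\tilde u$. Its residue characteristic is not $\ell$, so its group of principal units is $\ell$-divisible and is killed by $\psi_1$. Thus $\tilde u|_{L_1}=u_1$, and $\tilde u|_F=u$. ∎

*Proof of Corollary C.* An infinite finitely generated field that is not global either has transcendence degree at least $2$ over its prime field, or has transcendence degree $1$ over the sub-$p$-adic field $\mathbb Q$. So Theorem A applies to it.

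For a curve $X$, the rational valuations of $K(X)/K$ correspond to the points of $X(K^i)$. This gives part 1.

For part 2, a section gives a rational valuation, whose centre on $X$ is a $K$-point. Conversely, a smooth $K$-point embeds $K(X)$ in an iterated Puiseux series field over $K$. The absolute Galois group of that field maps isomorphically onto $G_K$, which gives a section. ∎
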